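\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Almost flat manifolds of large dimension need not be aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

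\begin{abstract}
We show that any compact homogeneous space, after multiplication by a suitable nilmanifold, admits a metric with $|\sec|\le 1$ and diameter less than any prescribed positive number. Thus no dimension independent pinching in Gromov's almost flat manifolds theorem implies asphericity. More generally, if the dimension is allowed to grow, one can collapse along the orbits of any compact Lie group keeping the curvature bounded on both sides.
\end{abstract}

\maketitle

\section{Introduction}

Gromov's Almost Flat Manifolds Theorem \cite{Gr,BK}, in the form given to it by Ruh \cite{Ruh}, provides for every $n$ a number $\eps(n)>0$ such that a closed $n$-manifold with $|\sec|\le 1$ and $\diam\le\eps(n)$ is an infranilmanifold. It is the basis of the collapsing theory of Cheeger, Fukaya and Gromov \cite{CFG}. Kapovitch \cite{Kap} proved an analogue in which the lower bound is imposed only on the Bakry--Emery Ricci curvature. For recent work on nonsmooth spaces with such mixed bounds see \cite{HZ}. The central step in \cite{Kap}, and a large part of Gromov's proof, is to show that the manifold is aspherical. The constants in these results depend on the dimension.

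The purpose of this paper is to show that asphericity fails if the diameter is only assumed to be smaller than a universal constant.

Let us recall what was known. Guzhvina \cite{Guz} showed that $\eps(n)$ has to go to zero as $n\to\infty$. Her examples are solvmanifolds. Their fundamental groups are not virtually nilpotent, but their universal covers are still diffeomorphic to $\R^n$. This left open the possibility that a universal bound on the diameter forces $M$ to be an infrasolvmanifold, or at least to be aspherical. In constant positive curvature there is a universal bound: by a theorem of Gorodski, Lange, Lytchak and Mendes \cite{GLLM}, a quotient of a unit sphere of dimension at least two by a group of isometries is either a point or has diameter bounded below independently of the dimension. Kapovitch, Lebedeva and Petrunin \cite[Question 7.22]{KLP} ask whether a universal bound rules out simply connected manifolds. As far as we know, no non-aspherical manifolds with $|\sec|\le 1$ and arbitrarily small diameter have been constructed before.

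We prove

\begin{theorem}[Main Theorem]\label{thm:main}
Let $P$ be a closed connected manifold on which a compact Lie group acts transitively. Then for any $\eps>0$ there is a closed nilmanifold $Y$ such that $Y\times P$ admits a locally homogeneous Riemannian metric with
\[
|\sec|\le 1\quad\text{and}\quad \diam\le\eps .
\]
\end{theorem}

Take for $P$ a sphere, the quotient of $SU(r)$ by a finite subgroup, or $\mathbb{CP}^2$. This gives

\begin{corollary}\label{cor:top}
For any $\eps>0$, each of the following occurs for some closed manifold $M$ with $|\sec|\le 1$ and $\diam\le \eps$.
\begin{enumerate}
\item The universal cover of $M$ is diffeomorphic to $S^r\times\R^d$, where $r\ge 2$ is prescribed.
\item A prescribed finite group is a direct factor of $\pi_1(M)$.
\item The first rational Pontryagin class of $M$ is not zero.
\end{enumerate}
\end{corollary}

The construction is explicit and gives the following estimate.

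\begin{theorem}\label{thm:rate}
There is a universal constant $C$ such that for any $n\ge 2$ there is a closed $n$-manifold $M$ with $\pi_2(M)\neq0$, $|\sec|\le 1$ and $\diam\le C(\log n)^{-1/4}$.
\end{theorem}

These results come from a general way of collapsing. Let a compact connected Lie group $K$ with a bi-invariant metric act isometrically on $(X,g)$. For $a$ in the Lie algebra $\fk$ of $K$ denote by $a^\#$ the corresponding Killing field. The \emph{Cheeger deformation} \cite{Che} of $g$ is the family of metrics $g_t$, $t>0$, given by
\begin{equation}\label{eq:cheeger}
|W|^2_{g_t}=\min_{a\in\fk}\left(|W-a^\#|_g^2+t^{-1}|a|^2\right).
\end{equation}
As $t\to\infty$ the orbits shrink and $(X,g_t)$ converges to $X/K$. Lower curvature bounds survive this process, but if $K$ is not abelian then upper bounds are in general lost. This agrees with the fact that the local symmetries of a collapse with bounded curvature are nilpotent \cite{CFG}. We show that the upper bound can be recovered by adding a tiny nilmanifold factor.

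\begin{theorem}[Collapsing Theorem]\label{thm:collapse}
Let $(X,g)$ be a closed connected Riemannian manifold with $\kappa_-\le\sec\le\kappa_+$, where $\kappa_-\le 0\le\kappa_+$. Let $K$ be a compact connected Lie group acting isometrically on $X$. Then for any $t,\eps>0$ there are a closed nilmanifold $Y$ and a metric on $Y\times X$ such that
\begin{enumerate}
\item $\kappa_--\eps\le\sec\le\kappa_++\eps$;
\item the projection $Y\times X\to (X,g_t)$ is a Riemannian submersion whose fibers have diameter $\le\eps$.
\end{enumerate}
If $K$ acts transitively then this metric is locally homogeneous.
\end{theorem}

In bounded dimension, a Gromov--Hausdorff limit of closed manifolds with bounded diameter and $|\sec|\to0$ is a flat orbifold. When the dimension is unbounded we get a much larger class of limits.

\begin{corollary}\label{cor:limits}
\begin{enumerate}
\item Let $X$ be as in Theorem~\ref{thm:collapse} and let $K$ be any compact group of isometries of $X$. Then $X/K$ is a Gromov--Hausdorff limit of closed manifolds $M_i$ with $\kappa_--1/i\le\sec\le\kappa_++1/i$.
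\item Let $G$ be a compact connected Lie group with a bi-invariant metric and let $H\subset G\times G$ be a closed subgroup. Then the double quotient $G/\!\!/H$ is a Gromov--Hausdorff limit of closed manifolds $M_i$ with $|\sec|\le 1/i$.
\end{enumerate}
\end{corollary}

For example, round spheres, all their isometric quotients, and the exotic sphere of Gromoll and Meyer \cite{GM} are limits of closed manifolds whose curvature goes to zero uniformly.

All our examples have infinite fundamental group, and we do not settle the simply connected question of \cite{KLP}. In Section~\ref{sec:sc} we prove that a simply connected example cannot be locally homogeneous, and cannot be obtained by collapsing along local Killing fields to a manifold of bounded dimension.

Let us describe the idea of the proof. The group of $H^1$-paths in $K$ starting at the identity acts simply transitively and isometrically on the Hilbert space $L^2([0,1],\fk)$ by gauge transformations. So it carries a flat invariant metric. Terng and Thorbergsson \cite{TT} showed that the resulting map from the Hilbert space to $K$ is a Riemannian submersion; see also \cite{LPZ}. Thus in infinite dimensions a flat group can have a curved quotient. To get closed manifolds of small diameter we need to replace the path group by a finite dimensional group with arbitrarily fine lattices, that is, by a nilpotent one.

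We do this by working with polynomial paths in $\fk$ and measuring them on a thin complex neighborhood of $[0,1]$. Since the neighborhood is thin, a real polynomial is almost real on it. This implies that the metric remains almost flat. Since the neighborhood is open and connected, a long enough jet of a polynomial at $0$ almost determines its value at $1$. So we can divide by the polynomials vanishing to high order at $0$, and evaluation at $1$ survives as an almost homomorphism. The outcome is a nilpotent Lie algebra with tiny curvature and an almost homomorphism onto $\fk$ which is far from zero (Theorem~\ref{thm:approx}). There is a similar phenomenon for a single operator: a self-adjoint operator with spectrum $[0,1]$ is a norm limit of nilpotent operators \cite{Her}.

We then view the almost homomorphism as a connection on the trivial bundle $Y\times X\to Y$. Its curvature is small, so the total space is locally almost a product. On the other hand, a short horizontal path can travel a long way along a $K$-orbit in $X$, and this makes the diameter small.

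In Section~\ref{sec:flat} we estimate the curvature of a Lie group having a flat connection which almost preserves the metric. Section~\ref{sec:ladder} contains the estimates for polynomials. The nilpotent groups are constructed in Section~\ref{sec:approx}, and the Collapsing Theorem is proved in Section~\ref{sec:collapse}. The remaining results stated above are derived in Section~\ref{sec:main}. Section~\ref{sec:sc} deals with simply connected manifolds.

Throughout the paper $C$ denotes a universal constant which may change from line to line. In particular it does not depend on any dimension. Norms of tensors are operator norms.

\section{Flat connections which almost preserve the metric}\label{sec:flat}

Let $N$ be a Lie group with a left invariant metric. We identify its Lie algebra $\fn$ with the space of left invariant vector fields. A left invariant connection is then a linear map $D\colon\fn\to\End(\fn)$. It is torsion free and flat if and only if
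\begin{equation}\label{eq:lsa}
D_uv-D_vu=[u,v],\qquad [D_u,D_v]=D_{[u,v]}.
\end{equation}

\begin{lemma}\label{lem:curv}
Suppose that $D$ satisfies \eqref{eq:lsa}, and that for some $0<\delta\le 1$ and all $u,v\in\fn$
\[
|D_uv|\le 6|u||v|,\qquad |\langle D_uv,v\rangle|\le\delta|u||v|^2 .
\]
Then the Levi-Civita connection and the curvature tensor of $N$ satisfy
\[
|\nabla_uv|\le 9|u||v|,\qquad |R(u,v)w|\le 126\,\delta\,|u||v||w| .
\]
\end{lemma}

\begin{proof}
Let $S_u$ be the symmetric part of $D_u$. By assumption $|S_u|\le\delta|u|$. Define $T$ by
\[
\langle T_uv,w\rangle=-\langle S_uv,w\rangle-\langle S_vu,w\rangle+\langle S_wu,v\rangle .
\]
Then $T_uv=T_vu$, and the symmetric part of $T_u$ is $-S_u$. Therefore $D+T$ is torsion free and metric, that is, $\nabla=D+T$. Since $|T_u|\le3\delta|u|$, this gives the first estimate.

By \eqref{eq:lsa} we have $|[u,v]|\le 12|u||v|$ and
\[
R(u,v)=[\nabla_u,\nabla_v]-\nabla_{[u,v]}=[D_u,T_v]+[T_u,D_v]+[T_u,T_v]-T_{[u,v]} .
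\]
The norms of the four terms are at most $36\delta$, $36\delta$, $18\delta^2$ and $36\delta$ times $|u||v|$.
\end{proof}

\section{Polynomials on a ladder}\label{sec:ladder}

Fix an integer $m\ge 3$ and set
\[
h=\frac1m,\qquad k=m\cdot 16^m .
\]
Consider the rectangle
\[
Q=\{z\in\mathbb C\ :\ -h\le\re z\le 1+h,\ \ |\im z|\le h\}.
\]
Let $\cL\subset Q$ be the \emph{ladder} formed by the two horizontal sides of $Q$ and the vertical segments $Q\cap\{\re z=jh\}$, $j=-1,0,\dots,m+1$. It is a connected graph which contains $0$ and $\partial Q$. Its total length is $4+10h<16$.

Let $V$ be a Euclidean space, and give $V\otimes\mathbb C$ the induced Hermitian product. We consider polynomials $u(z)$ with coefficients in $V$ such that $u(0)=0$. They take values in $V\otimes\mathbb C$, and at real points they take values in $V$. We equip the real vector space of such polynomials with the inner product
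\begin{equation}\label{eq:product}
\langle u,v\rangle=\re\int_\cL\langle u'(z),v'(z)\rangle\,|dz| ,
\end{equation}
and denote the corresponding norm by $\|u\|$. Note that $\|u\|^2$ is the sum of the squared norms of the coordinates of $u$ in an orthonormal basis of $V$.

\begin{lemma}\label{lem:ladder}
Any such polynomial $u$ satisfies the following.
\begin{enumerate}
\item\label{it:sup} $|u|\le 4\|u\|$ on $Q$.
\item\label{it:im} $|\im u|\le\sqrt{2h}\,\|u\|$ on $\cL$.
\item\label{it:small} If $u$ is divisible by $z^{k+1}$ then $|u(1)|\le 4^{1-m}\|u\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If two points $z,z'$ are joined in $\cL$ by a simple arc of length $\ell$, then $|u(z)-u(z')|\le\sqrt\ell\,\|u\|$ by the Cauchy--Schwarz inequality. Taking $z'=0$ we get $|u|\le4\|u\|$ on $\cL$, and \eqref{it:sup} follows from the maximum principle. Any point of $\cL$ is joined to a real point by an arc in $\cL$ of length at most $2h$. This gives \eqref{it:im}.

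It is enough to prove \eqref{it:small} for each coordinate, so let $V=\R$. We can assume that $4\|u\|=1$, so that $|u|\le 1$ on $Q$. For $x\in[0,1]$ the closed disc $B_h(x)$ lies in $Q$. Put
\[
x_j=\frac{jh}{4},\qquad s_j=\max_{B_{h/4}(x_j)}|u|,\qquad j=0,\dots,4m .
\]
By the Schwarz lemma $s_0\le 4^{-k}$. For $j<4m$, Hadamard's three circles theorem with the radii $h/4$, $h/2$, $h$ gives $|u|\le\sqrt{s_j}$ on $B_{h/2}(x_j)$. This disc contains $B_{h/4}(x_{j+1})$, and hence $s_{j+1}\le\sqrt{s_j}$. Since $x_{4m}=1$ we conclude that
\[
|u(1)|\le s_{4m}\le 4^{-k/16^m}=4^{-m}=4^{1-m}\|u\| .\qedhere
\]
\end{proof}

\section{Approximation Theorem}\label{sec:approx}

Let $K$ be a compact connected Lie group of positive dimension with a bi-invariant metric. We scale this metric so that
\begin{equation}\label{eq:norm}
|[a,b]|\le|a||b|\quad\text{for all }a,b\in\fk .
\end{equation}

\begin{theorem}[Approximation Theorem]\label{thm:approx}
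For any integer $m\ge3$ and any $t>0$ there are a simply connected nilpotent Lie group $N$ of dimension $m\,16^m\dim K$, a left invariant metric on $N$, and a linear map $\theta\colon\fn\to\fk$ with the following properties.
\begin{enumerate}
\item\label{it:curv} For all unit $u,v,w\in\fn$ we have $|\nabla_uv|\le C\sqrt t$ and $|R(u,v)w|\le Ct/\sqrt m$.
\item\label{it:onto} $\theta\theta^*=t\cdot\Id$.
\item\label{it:hom} The map $F(u,v)=[\theta u,\theta v]-\theta[u,v]$ satisfies $|F(u,v)|\le Ct\,4^{-m}|u||v|$.
\item\label{it:equiv} $K$ acts on $N$ by isometric automorphisms, and $\theta$ is equivariant with respect to this action and the adjoint action on $\fk$.
\item\label{it:lattice} $N$ contains cocompact lattices $\Gamma$ with $\diam(\Gamma\backslash N)$ arbitrarily small.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the notation of Section~\ref{sec:ladder}. Let $\cH$ be the completion of $z\R[z]$ with respect to \eqref{eq:product}, and let $\cI\subset\cH$ be the closure of $z^{k+1}\R[z]$. Then $\fk\otimes\cH$ is the completion of the space of $\fk$-valued polynomials vanishing at $0$.

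By Lemma~\ref{lem:ladder}\eqref{it:sup} and Cauchy's estimates, the value at $1$ and the Taylor coefficients at $0$ are continuous functionals on $\cH$. The first $k$ Taylor coefficients vanish exactly on $\cI$. Indeed, if polynomials $f_j$ converge to an element on which they vanish, then the Taylor polynomials of $f_j$ of degree $k$ converge to zero and can be subtracted from $f_j$. Therefore
\[
\cH/\cI=z\R[z]\big/z^{k+1}\R[z].
\]

\smallskip
\noindent\emph{Step 1. The Lie algebra and its curvature.}
For $\fk$-valued polynomials $u,v$ vanishing at $0$, let $[u,v]$ be their pointwise bracket and set
\[
(u\circ v)(z)=\int_0^z[u(\zeta),v'(\zeta)]\,d\zeta .
\]
By differentiating both sides and using the Leibniz rule and the Jacobi identity we see that
\begin{equation}\label{eq:circ}
u\circ v-v\circ u=[u,v],\qquad u\circ(v\circ w)-v\circ(u\circ w)=[u,v]\circ w .
\end{equation}

For $a\in\fk$ the operator $\ad_a$ on $\fk\otimes\mathbb C$ is skew-Hermitian, and its norm is at most $|a|$ by \eqref{eq:norm}. Hence for $c\in\fk\otimes\mathbb C$ the operator $\ad_c$ has norm at most $\sqrt2|c|$, and its Hermitian part $i\ad_{\im c}$ has norm at most $|\im c|$. Since $(u\circ v)'=\ad_uv'$, parts \eqref{it:sup} and \eqref{it:im} of Lemma~\ref{lem:ladder} give
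\begin{equation}\label{eq:bounds}
\|u\circ v\|\le 6\|u\|\|v\|,\qquad |\langle u\circ v,v\rangle|\le\sqrt{2h}\,\|u\|\|v\|^2 .
\end{equation}
In particular $\|[u,v]\|\le12\|u\|\|v\|$. So both operations extend by continuity to $\fk\otimes\cH$, and \eqref{eq:circ} and \eqref{eq:bounds} continue to hold there.

If one of the polynomials $u,v$ is divisible by $z^{k+1}$ then so is $u\circ v$. Thus $\fk\otimes\cI$ is a two-sided ideal, and both operations descend to
\[
\fn=(\fk\otimes\cH)/(\fk\otimes\cI)=\fk\otimes\left(z\R[z]\big/z^{k+1}\R[z]\right).
\]
This is a nilpotent Lie algebra of dimension $k\dim K$. Let $N$ be the corresponding simply connected group.

We identify $\fn$ with the orthogonal complement $\fk\otimes\cI^\perp$, and this defines the inner product on $\fn$. Let $\Pi$ be the orthogonal projection onto this complement. The two operations on $\fn$ become
\[
[u,v]_\fn=\Pi[u,v],\qquad D_uv=\Pi(u\circ v).
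\]
By \eqref{eq:circ} the connection $D$ satisfies \eqref{eq:lsa}. For $u,v\in\fn$ we have $|D_uv|\le\|u\circ v\|$ and $\langle D_uv,v\rangle=\langle u\circ v,v\rangle$. Hence by \eqref{eq:bounds} Lemma~\ref{lem:curv} applies with $\delta=\sqrt{2/m}$. We get that for unit $u,v,w\in\fn$
\begin{equation}\label{eq:unscaled1}
|\nabla_uv|\le 9,\qquad |R(u,v)w|\le C/\sqrt m .
\end{equation}

\smallskip
\noindent\emph{Step 2. The almost homomorphism.}
For $u\in\fn=\fk\otimes\cI^\perp$ define $\theta u=u(1)$. Evaluation at $1$ is a homomorphism on $\fk\otimes\cH$, and therefore
\[
F(u,v)=\big([u,v]-\Pi[u,v]\big)(1).
\]
The element in parentheses is the orthogonal projection of $[u,v]$ to $\fk\otimes\cI$. By Lemma~\ref{lem:ladder}\eqref{it:small} this implies
\begin{equation}\label{eq:unscaled2}
|F(u,v)|\le 12\cdot4^{1-m}|u||v| .
\end{equation}

We have $\theta=\Id\otimes\varphi$, where $\varphi\colon\cI^\perp\to\R$ is evaluation at $1$. Thus $\theta\theta^*=c^2\Id$, where $c$ is the norm of $\varphi$. We claim that $c\ge1/8$. The polynomial $z$ has norm at most $4$. Write $z=f+f_0$ with $f\in\cI^\perp$ and $f_0\in\cI$. Then both summands have norm at most $4$, and
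\[
\varphi(f)=1-f_0(1)\ge1-4\cdot4^{1-m}\ge\tfrac12 .
\]
This proves the claim.

Now multiply the inner product on $\fn$ by $c^2/t$. Then \eqref{it:onto} holds. Since $c\ge 1/8$, the estimates \eqref{eq:unscaled1} and \eqref{eq:unscaled2} turn into \eqref{it:curv} and \eqref{it:hom}. The adjoint action of $K$ on the first factor of $\fk\otimes\cI^\perp$ gives \eqref{it:equiv}.

\smallskip
\noindent\emph{Step 3. Lattices.}
A compact Lie algebra has a basis with rational structure constants; on the semisimple part it is obtained from a Chevalley basis. Multiplying such a basis of $\fk$ by $z,\dots,z^k$ we get a basis of $\fn$ with rational structure constants. By Malcev's criterion \cite[Theorem 2.12]{Rag}, $N$ then contains a cocompact lattice $\Gamma_1$.

For $s>0$ the substitution $u(z)\mapsto u(sz)$ defines an automorphism $\sigma_s$ of $\fn$, and hence of $N$. It acts on $\fk\otimes z^j$ as multiplication by $s^j$, so its operator norm $|\sigma_s|$ goes to $0$ as $s\to0$. It induces a $|\sigma_s|$-Lipschitz diffeomorphism $\Gamma_1\backslash N\to\sigma_s(\Gamma_1)\backslash N$. This proves \eqref{it:lattice}.
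\end{proof}

\begin{remark}
With this method the dimension has to grow exponentially. Kahan \cite{Kah} proved that an $n\times n$ matrix $Z$ with real spectrum satisfies $|Z-Z^*|\le(\log_2n+1)|Z+Z^*|$. The operators $D_u$ above are nilpotent. So if their symmetric parts have norm at most $\delta|u|$, then the norm of the bracket of $\fn$ is at most $C\delta\log\dim\fn$. For nonabelian $K$ the norm of the bracket must stay bounded away from zero if $\theta$ is to satisfy \eqref{it:onto} and \eqref{it:hom}.
\end{remark}

\section{Collapsing Theorem}\label{sec:collapse}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
We can assume that $\dim K>0$. Scaling the metric on $K$ only changes the parameter in \eqref{eq:cheeger}, so we can also assume \eqref{eq:norm}. We use the convention $a^\#(x)=\frac{d}{ds}\big|_{s=0}\exp(-sa)x$, for which $[a^\#,b^\#]=[a,b]^\#$. Choose $\mu$ such that
\[
|a^\#|\le\mu|a|\quad\text{and}\quad|\nabla a^\#|\le\mu|a|\quad\text{on $X$, for all }a\in\fk .
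\]
Let $N$ and $\theta$ be given by the Approximation Theorem for the given $t$ and for an integer $m$ to be chosen later.

\smallskip
\noindent\emph{Step 1. The metric.}
For $u\in\fn$ consider the vector field $\hat u=u+(\theta u)^\#$ on $N\times X$. We will call the fields $\hat u$ horizontal and the vectors tangent to $X$ vertical. Define a metric on $N\times X$ by
\[
|\hat u+W|^2=|u|^2+|W|^2_g\quad\text{for }u\in\fn,\ W\in TX .
\]
It is invariant under left translations of the first factor. Therefore it descends to $Y\times X$, where $Y=\Gamma\backslash N$ and $\Gamma$ is any lattice. By Theorem~\ref{thm:approx}\eqref{it:equiv} it is also invariant under the diagonal action of $K$ on $N\times X$. So if $K$ is transitive on $X$ then $N\times X$ is homogeneous.

\smallskip
\noindent\emph{Step 2. The projection to $X$.}
A tangent vector $(u,W)$ of the product has squared length
\[
|u|^2+|W-(\theta u)^\#|_g^2 .
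\]
Since $\theta\theta^*=t\cdot\Id$, the minimum of $|u|^2$ over all $u$ with $\theta u=a$ is $t^{-1}|a|^2$. Comparing with \eqref{eq:cheeger} we see that the shortest vector projecting to $W$ has length $|W|_{g_t}$. This means that $Y\times X\to(X,g_t)$ is a Riemannian submersion.

A vector $(u,0)$ tangent to its fiber has squared length at most $(1+t\mu^2)|u|^2$. By Theorem~\ref{thm:approx}\eqref{it:lattice}, for any given $m$ we can choose $\Gamma$ so that the fibers have diameter $\le\eps$. The choice of $\Gamma$ has no effect on the curvature.

\smallskip
\noindent\emph{Step 3. The curvature.}
Here we use the other projection, $N\times X\to N$. It is a Riemannian submersion with fibers isometric to $(X,g)$. The flow of $\hat u$ maps fibers to fibers isometrically, and hence the fibers are totally geodesic. We have
\[
[\hat u,\hat v]=\widehat{[u,v]}+F(u,v)^\# ,
\]
so that O'Neill's tensor is given by $A_{\hat u}\hat v=\frac12F(u,v)^\#$. Let $\eta=Ct\,4^{-m}$ be the bound for $F$ from Theorem~\ref{thm:approx}\eqref{it:hom}. Then
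\begin{equation}\label{eq:A}
|A_{\hat u}\hat v|\le\mu\eta|u||v|,\qquad |A_{\hat u}W|\le\mu\eta|u||W| .
\end{equation}
The second inequality follows from the first because $A_{\hat u}$ is skew-symmetric and interchanges horizontal and vertical vectors.

Next we estimate $\nabla A$. Let $u,v,w\in\fn$ and vertical vectors $W,W'$ have unit length. As the fibers are totally geodesic, $\nabla_W\hat u$ is horizontal and equals $A_{\hat u}W$. Therefore
\begin{align*}
\langle(\nabla_WA)_{\hat u}\hat v,W'\rangle
={}&\tfrac12\langle\nabla_W F(u,v)^\#,W'\rangle\\
&-\langle A_{A_{\hat u}W}\hat v,W'\rangle-\langle A_{\hat u}A_{\hat v}W,W'\rangle ,
\end{align*}
and so
\begin{equation}\label{eq:dA1}
|\langle(\nabla_WA)_{\hat u}\hat v,W'\rangle|\le\mu\eta+2\mu^2\eta^2 .
\end{equation}
For the same reason, for any $a\in\fk$ the vertical part of $\nabla_{\hat w}a^\#$ is $[\hat w,a^\#]=[\theta w,a]^\#$. The horizontal part of $\nabla_{\hat w}\hat u$ is $\widehat{\nabla_wu}$. Hence
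\[
\langle(\nabla_{\hat w}A)_{\hat u}\hat v,W'\rangle
=\tfrac12\Big\langle\big([\theta w,F(u,v)]-F(\nabla_wu,v)-F(u,\nabla_wv)\big)^\#,W'\Big\rangle .
\]
By parts \eqref{it:curv} and \eqref{it:onto} of Theorem~\ref{thm:approx} this gives
\begin{equation}\label{eq:dA2}
|\langle(\nabla_{\hat w}A)_{\hat u}\hat v,W'\rangle|\le C\sqrt t\,\mu\eta .
\end{equation}

Let $R^0$ be the sum of the curvature tensor of $N$, evaluated on horizontal components, and the curvature tensor of $(X,g)$, evaluated on vertical components. Recall O'Neill's equations \cite[Theorem 9.28]{Bes} in the case of totally geodesic fibers. They express the value of $R-R^0$ on four vectors, each of which is horizontal or vertical, as a sum of at most four terms. Each term is either an inner product of two values of $A$, or one of the derivatives estimated in \eqref{eq:dA1} and \eqref{eq:dA2}. Splitting four arbitrary unit vectors into components and using \eqref{eq:A}--\eqref{eq:dA2} we obtain
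\[
|R-R^0|\le C\big((1+\sqrt t)\mu\eta+\mu^2\eta^2\big).
\]

Now take two orthonormal vectors. Their vertical components span a parallelogram of area at most $1$, and $\kappa_-\le0\le\kappa_+$. So the contribution of $X$ to $R^0$ on the plane of these vectors lies in $[\kappa_-,\kappa_+]$. The contribution of $N$ is at most $Ct/\sqrt m$ in absolute value. Altogether we have $\kappa_--E\le\sec\le\kappa_++E$, where
\begin{equation}\label{eq:error}
E=C\left(\frac{t}{\sqrt m}+(1+\sqrt t)\,t\mu\,4^{-m}+t^2\mu^2\,16^{-m}\right).
\end{equation}
Since $t$ and $\mu$ do not depend on $m$, we have $E\le\eps$ for all large $m$. This finishes the proof of the Collapsing Theorem.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rate}]
We can assume that $\dim P>0$. Let $K$ be the identity component of the given group. It is still transitive on $P$. Fix a bi-invariant metric on $K$ satisfying \eqref{eq:norm}, and let $g_P$ be the induced normal homogeneous metric on $P$. Thus
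\[
|W|_{g_P}=\min\{|a|\ :\ a^\#(x)=W\}\quad\text{for }W\in T_xP .
\]
Let $m\ge 3$ and $\rho=m^{1/4}$. We apply the construction of Section~\ref{sec:collapse} to $(X,g)=(P,\rho^2g_P)$ with $t=1$. By \eqref{eq:cheeger} the deformed metric is
\[
g_1=\frac{1}{1+\rho^{-2}}\,g_P\le g_P .
\]
Choose the lattice so that the fibers of $Y\times P\to P$ have diameter at most $1$. Then
\[
\diam(Y\times P)\le\diam(P,g_P)+1 .
\]

Let $C_P$ denote a constant depending only on $K$, its metric and its action on $P$. We have $|\sec_X|\le C_P/\sqrt m$, and we can take $\mu=C_P\,m^{1/4}$. By \eqref{eq:error} the curvature of $Y\times P$ satisfies $|\sec|\le C_P/\sqrt m$. After rescaling we get a locally homogeneous metric on $Y\times P$ with
\[
|\sec|\le1,\qquad \diam\le C_P\,m^{-1/4},\qquad \dim Y=m\,16^m\dim K .
\]
Taking $m$ large proves the Main Theorem.

Now let $P=S^2$ and $K=SO(3)$. For large $n$ choose the largest $m$ such that $3m\,16^m+2\le n$. Then $\log n\le Cm$. The product of $Y\times S^2$ with a tiny flat torus of complementary dimension satisfies the conclusion of Theorem~\ref{thm:rate}. For the finitely many remaining values of $n$ we use $S^2\times T^{n-2}$ and increase $C$.
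\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limits}]
(1) Suppose first that $K$ is connected. Then $(X,g_t)\to X/K$ as $t\to\infty$, and the claim follows from the Collapsing Theorem.

In general, embed $K$ into $G=SO(r)$ and give $G$ a bi-invariant metric scaled by a large factor $\rho^2$. Let $X'=(X\times G)/K$, where $K$ acts on $G$ by right translations. This is a closed connected manifold. The connected group $G$ acts on it isometrically, and $X'/G$ is isometric to $X/K$.

The Killing field $Z$ on $X\times G$ corresponding to a unit vector of $\fk$ satisfies $|Z|\ge\rho$, while $|\nabla Z|$ is bounded independently of $\rho$. For horizontal $u,v$ we have $\langle A_uv,Z\rangle=-\langle v,\nabla_uZ\rangle$. Hence O'Neill's tensor of $X\times G\to X'$ is $O(1/\rho)$, and therefore $\kappa_-\le\sec_{X'}\le\kappa_++O(\rho^{-2})$. It remains to apply the connected case to the action of $G$ on $X'$ and to let $\rho\to\infty$.

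(2) We use a finite dimensional version of the map of Terng and Thorbergsson, cf.\ \cite{TT,LPZ}. Let $X=G^j$ with the product metric multiplied by $j$. Then $0\le\sec_X\le O(1/j)$. The group $K=G^{j-1}\times H$ acts isometrically on $X$ by
\[
(x_1,\dots,x_j)\mapsto(h_1x_1c_1^{-1},\,c_1x_2c_2^{-1},\,\dots,\,c_{j-1}x_jh_2^{-1}),
\]
where $(c_1,\dots,c_{j-1})\in G^{j-1}$ and $(h_1,h_2)\in H$. The multiplication map $X\to G$ is $H$-equivariant, and its fibers are the orbits of $G^{j-1}$. It is a Riemannian submersion because the minimum of $j\sum|v_i|^2$ subject to $\sum v_i=v$ is $|v|^2$. Thus $X/K$ is isometric to $G/\!\!/H$ for every $j$. Now apply (1) and let $j\to\infty$.
\end{proof}

\section{Simply connected manifolds}\label{sec:sc}

The manifolds in the Main Theorem are locally homogeneous. Further, the fibers of $Y\times P\to P$ are the orbits of a locally constant sheaf of Killing fields, namely of the right invariant fields of $N$. This sheaf has nontrivial unipotent monodromy. We finish by showing that a simply connected example can have neither of these features. This section is not used in the rest of the paper.

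\begin{proposition}\label{prop:sc}
Let $M$ be a closed simply connected manifold of positive dimension with $|\sec|\le1$ and $\diam\le1/10$.
\begin{enumerate}
\item $M$ is not locally homogeneous.
\item Let $M\to B^d$, $d\ge1$, be a Riemannian submersion with connected fibers whose vertical spaces are spanned by a locally constant sheaf of Killing fields. Then $-1\le\sec_B\le13$. Consequently $\diam M\ge c(d)>0$, where $c(d)$ does not depend on $\dim M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z$ be a Killing field on $M$ and let $S=\max|Z|$. Along any unit speed geodesic $Z$ is a Jacobi field. So its inner product $f$ with a unit parallel field satisfies $|f|\le S$ and $|f''|\le S$. Expanding $f(1)-f(-1)$ by Taylor's formula we get $|f'(0)|\le\frac32S$. Thus $|\nabla Z|\le\frac32S$ everywhere, and the diameter bound gives $|Z|\ge\frac{17}{20}S$. We conclude that a nonzero Killing field has no zeros and satisfies
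\begin{equation}\label{eq:killing}
|\nabla Z|\le2|Z|\quad\text{at every point.}
\end{equation}

(1) If $M$ is locally homogeneous then it is homogeneous, since it is complete and simply connected. By the above, the identity component $G$ of its isometry group has finite stabilizers. Hence $M=G$ is a compact simply connected Lie group with a left invariant metric. In particular $G$ is semisimple.

By \eqref{eq:killing} we have $|[Z,Z']|\le4|Z||Z'|$ on the Lie algebra of $G$. Integrating along a shortest geodesic from the identity to $x\in G$ we get
\[
|\Ad_x^{-1}Z-Z|\le(e^{4/10}-1)|Z|\le\tfrac12|Z| .
\]
For $Z\neq0$ this is impossible, because the average of $\Ad_x^{-1}Z$ over $G$ is central and hence is zero.

(2) Since $M$ is simply connected the sheaf is constant. So any vertical vector is the value of a globally defined vertical Killing field $Z$. For unit horizontal $u,v$ we have $|\langle A_uv,Z\rangle|=|\langle v,\nabla_uZ\rangle|\le2|Z|$ by \eqref{eq:killing}. Hence $|A_uv|\le2$, and O'Neill's formula gives $-1\le\sec_B\le13$. The manifold $B$ is closed and simply connected, so it is not an infranilmanifold. By the Almost Flat Manifolds Theorem $\diam M\ge\diam B\ge\eps(d)/\sqrt{13}$.
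\end{proof}

Thus the infinite fundamental group is essential to our construction. Over $B=S^2$ the diameter of the total space can be arbitrarily small by the Main Theorem, while for simply connected total spaces of this kind it is bounded below by a universal constant.

\end{document}
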